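# The optimal rate of convergence of the Gaussian β-ensemble characteristic polynomial to the stochastic Airy function

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lambert and Paquette coupled the characteristic polynomial of the Gaussian β-ensemble at the edge with a log-normal multiple of the stochastic Airy function. Their coupling has a multiplicative error $(\log N)^{-1/6+\epsilon}$ and an additive error $N^{-1/6+\epsilon}$. For every $\beta>0$ we construct a coupling with total error $N^{-2/3}(\log N)^C$, and we prove that no coupling does better than order $N^{-2/3}$. We also obtain the rate $N^{-2/3}(\log N)^C$, in Kolmogorov distance, for the convergence of the largest eigenvalue to the Tracy–Widom$_\beta$ law.

## 1. Introduction

### 1.1 Setting

Fix $\beta>0$ and put
$$h=N^{-1/3},\qquad \sigma=2/\sqrt\beta,\qquad \gamma=\sqrt{2/\beta},\qquad \kappa=\tfrac12-\tfrac1\beta .$$
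Let $b_n\sim\mathcal N(0,2/\beta)$ and $a_n\sim\chi_{\beta n}/\sqrt\beta$ be independent. Define $P_{-1}=0$, $P_0=1$ and
$$P_{n+1}(x)=(x-b_{n+1})P_n(x)-a_n^2P_{n-1}(x).$$
By [DE], the zeros of $P_N$ form the Gaussian β-ensemble, with density proportional to $\prod_{i<j}|x_i-x_j|^\beta e^{-\beta\sum x_i^2/4}$. Set
$$\Psi_n(\lambda)=\frac{N^{1/12}e^{-x^2/4}P_n(x)}{(2\pi)^{1/4}\sqrt{n!}},\qquad x=2\sqrt N+N^{-1/6}(\lambda+\kappa h),\tag{1.1}$$
and let $\lambda_1>\dots>\lambda_N$ be the zeros of $\Psi_N$.

Let $B$ be a two-sided Brownian motion. The stochastic Airy function $\mathrm{SAi}_\lambda(t)$ of [LP] is the decaying solution of $dy'=y\,((t+\lambda)dt+\sigma\,dB)$, normalized as in (F2) below. It is entire in $\lambda$ and has only real zeros. The zeros $\mathfrak z_1>\mathfrak z_2>\cdots$ of $\lambda\mapsto\mathrm{SAi}_\lambda(0)$ form the Airy$_\beta$ process of [RRV], and $\mathfrak z_1$ has the Tracy–Widom$_\beta$ law.

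### 1.2 Previous results

The normalization in [LP] is (1.1) with $\kappa$ replaced by $0$, up to a factor $1+O(h^2|\lambda|)$. The main result there (Theorems 1.5 and 1.8) is a coupling in which
$$\Psi_{N-t/h}(\lambda)=\frac{e^{G+\varepsilon_\lambda}}{\mathbb Ee^G}\big(\mathrm{SAi}_\lambda(t)+\Upsilon_\lambda(t)\big),\qquad \varepsilon_\lambda=O\big((\log N)^{\epsilon-1/6}\big),\quad \Upsilon_\lambda=O(N^{\epsilon-1/6}).$$
Here $G$ is Gaussian with variance $\frac2{3\beta}\log N+O(1)$, $\lambda$ lies in a compact real set, and $t$ lies in a window of length $N^{o(1)}$. The exceptional probability is $e^{-(\log N)^{1+\epsilon}}$.

Assiotis [A] extended the qualitative convergence to complex $\lambda$. Zhong [Z] gave a quantitative coupling of the extreme eigenvalues. Kwak [Kw] recently coupled the resolvents with Hilbert–Schmidt error of order $N^{-1/6}$, which is sharp for that norm.

To my knowledge, the rate $N^{-2/3}$ has been obtained only where exact formulas exist. It is known for eigenvalue distributions when $\beta\in\{1,2,4\}$; see Johnstone–Ma [JM] and Bornemann [Bo]. Forrester and Trinh [FT] obtained it for the one-point density when $\beta$ is an even integer, and identified the shift $\kappa h$ in that setting; see also [FRS].

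### 1.3 New results

**Theorem 1.** For every $\beta>0$ there are $C,c>0$ with the following property. Let $N\ge C$ and $\log N\le R\le N^c$. One can construct $(a_n,b_n)$, $B$, and real Gaussian variables $\mathfrak G_k$ ($k\in\mathbb Z$, $|kh|\le R$) on one probability space so that
$$\Big|\operatorname{Var}\mathfrak G_k-\tfrac2{3\beta}\log N\Big|\le C,\qquad |\mathbb Ee^{\mathfrak G_k}-1|\le R^CN^{-1/3},\tag{1.2}$$
and, with probability at least $1-e^{-R}$, the following hold for all these $k$ and all complex $|\lambda|\le R$.

(a) We have
$$\big|e^{-\mathfrak G_k}\Psi_{N-k}(\lambda)-\mathrm{SAi}_\lambda(kh)\big|\le R^CN^{-2/3}\max_{|\lambda'-\lambda|\le1}|\mathrm{SAi}_{\lambda'}(kh)|.$$

(b) If $|\operatorname{Im}\lambda|\ge R^CN^{-2/3}$, then
$$\left|\frac{e^{-\mathfrak G_k}\Psi_{N-k}(\lambda)}{\mathrm{SAi}_\lambda(kh)}-1\right|\le \frac{R^CN^{-2/3}}{|\operatorname{Im}\lambda|}.$$

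(c) For a single Wiener integral $\mathcal G$ of $B$, we have $|\mathfrak G_k-\mathcal G+\frac12\operatorname{Var}\mathcal G|\le R^CN^{-1/3}$.

**Theorem 2.** In the same coupling, with probability at least $1-e^{-R}$, we have $|\lambda_i-\mathfrak z_i|\le R^CN^{-2/3}$ for every $i$ with $|\mathfrak z_i|\le R$. Consequently, for every $\beta>0$ and every fixed $m$,
$$\sup_{x\in\mathbb R^m}\big|\mathbb P(\lambda_i\le x_i,\ i\le m)-\mathbb P(\mathfrak z_i\le x_i,\ i\le m)\big|\le C_m(\log N)^CN^{-2/3}.$$

**Theorem 3 (optimality).** Let $\beta>0$ and let $N$ be large. Let $a\in[\frac12,2]$ and $b\in[-1,1]$ be deterministic. For any coupling of $\Psi_N$ with $\mathrm{SAi}$ and any random scalar $\Gamma$, the variable
$$\mathcal E=1\wedge\sup_{|\lambda-2i|\le1}\left|\frac{\Gamma\,\Psi_N(a\lambda+b)}{\mathrm{SAi}_\lambda(0)}-1\right|$$
satisfies $\|\mathcal E\|_2\ge c_\beta\,(N^{-2/3}+|a-1|+|b|)$.

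So the exponent $2/3$ is optimal for every $\beta$. For $\beta\ne2$, omitting the shift $\kappa h$ forces an error of order at least $N^{-1/3}$.

I do not determine the optimal power of $\log N$. The proof also uses the specific laws of $a_n,b_n$, whereas the method of [LP] allows more general entries.

### 1.4 Method

The recurrence is exactly a Sturm–Liouville equation with point masses. We take the masses to be wavelet coefficients of $B$. After a change of gauge, the only error larger than $h^2$ is then a potential quadratic in the noise. We cancel it by moving the noise along a flow that preserves Gaussian measure.

The dyadic structure of this step is inspired by [KMT]. The idea of gaining accuracy by coupling polynomial perturbations of Gaussians comes from Davie's work on SDE schemes [Dav]. To sum the errors over the whole matrix, we make the noise amplitude a complex variable $s$ and use Cauchy's estimates.

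## 2. Conventions

Constants depend only on $\beta$, and $N$ is large. *With high probability* (w.h.p.) means outside an event of probability at most $N^Ce^{-R^2}$. This is stable under $N^C$ unions and is $o(e^{-R})$. We write $X\prec Y$, or $X=O_\prec(Y)$, if $|X|\le R^CY$ w.h.p. The exponent $c$ in Theorem 1 is chosen last, so that every power $R^C$ that occurs is at most $N^{1/100}$.

Let $\mathcal H_k$ be the $k$-th Wiener chaos of $B$. Write $\langle Z,f\rangle=\int f\,dB$, and call $f$ the kernel of this variable. For a symmetric Hilbert–Schmidt operator $A$, let $\mathcal Q(A)\in\mathcal H_2$ be the centered quadratic form $\langle Z,AZ\rangle-\operatorname{tr}A$. Its $L^2$ norm is $\sqrt2\|A\|_{HS}$. Integrals of Lipschitz functions against $dB$ are defined pathwise, by parts.

We use three known facts.

**(F1)** If $X$ lies in a sum of chaoses of bounded degree, hypercontractivity gives $X\prec\|X\|_2$. Conversely, if $|X|\le b$ w.h.p., then $\|X\|_2\le2b$ by the Paley–Zygmund inequality.

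**(F2)** For $s\in\mathbb C$ consider
$$y'=v,\qquad dv=y\,\omega,\qquad \omega=(t+\lambda)\,dt+s\sigma\,dB.\tag{2.1}$$
Let $y_\lambda(t;s)$ be the solution with $y(T)=0$ and $v(T)=-\pi^{-1/2}T^{1/4}e^{-\frac23T^{3/2}-\lambda\sqrt T}$. Put
$$G_T=\sigma\int_0^T\Big(\int_r^Te^{\frac43(r^{3/2}-u^{3/2})}du\Big)dB(r),\qquad S^T_\lambda(t)=e^{-G_T+\frac12\operatorname{Var}G_T}\,y_\lambda(t;1).$$
As $T\to\infty$, almost surely $S^T_\lambda(t)\to\mathrm{SAi}_\lambda(t)$ locally uniformly in $\lambda$. This is [LP, Definition 5.2 and Proposition 5.4], rewritten using [LP, Lemma 4.2]. Likewise $y_\lambda(t;0)\to\mathrm{Ai}(t+\lambda)$.

**(F3)** Let $\mathrm{He}_n$ be the monic Hermite polynomial for the weight $e^{-x^2/2}$. Let $x=2\sqrt{n+1/2}+n^{-1/6}\zeta$ with $1\le|\zeta|\le n^{1/10}$ and $|\arg\zeta|\le\pi/4$. Olver's uniform expansion [O] gives
$$n^{1/12}(2\pi)^{-1/4}(n!)^{-1/2}e^{-x^2/4}\mathrm{He}_n(x)=\mathrm{Ai}(\zeta)\big(1+O(|\zeta|^3n^{-2/3})\big).$$

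**Blocks.** Let $K$ be a large constant, fixed in Section 4. Put $J_0=\lceil R^K\rceil$ and $J_1=\lfloor NR^{-K}\rfloor$. For $j\ge J_0$ let
$$\ell_j=(3j/2)^{-1/3},\qquad t_j=\ell_j^{-2},\qquad R_j=R+\log j,$$
with $t_j$ rounded to $h\mathbb Z$ when $j\le J_1$. For $j<J_0$ keep $\ell_j=\ell_{J_0}$ and $R_j=R_{J_0}$. Choose these $t_j\in h\mathbb Z$ with spacing $(1+o(1))\ell_j$, including the point $0$ and ending just below $-R$.

Block $j$ is $(t_j,t_{j+1}]$, and it has length $(1+o(1))\ell_j$. Put
$$\theta_j=h/\ell_j,\qquad \mathcal D_j=\big\{(\lambda,s):\ |\lambda|\le\ell_j^{-2}R_j^{-1},\ |s|\le\ell_j^{-3/2}R_j^{-K/4}\big\}.$$
Then $\theta_j\le\theta_{J_1}\asymp R^{-K/3}$ for $j\le J_1$. The polydiscs $\mathcal D_j$ increase with $j$ and contain $\mathcal D=\{|\lambda|\le8R,\ |s|\le2\}$.

Finally, write $T_0=t_{J_0}$, $T_1=t_{J_1}$, $n_0=N-T_0/h$ and $n_1=N-T_1/h$. We take $T$ to be a sufficiently large $t_j$, depending on $N$ and $R$. All estimates are uniform in $T$.

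## 3. The coupling

### 3.1 A linear coupling

Let $\varphi$ be Daubechies' scaling function of order two [Dau], translated so that $\int x\varphi(x)\,dx=0$. It is continuous and supported in $[-3,3]$, its integer translates are orthonormal, and
$$\sum_i\varphi(x-i)=1,\qquad\sum_i i\,\varphi(x-i)=x.\tag{3.1}$$
Put $\delta=h/2$, $\tau_i=i\delta$, $\varphi_i(t)=\delta^{-1/2}\varphi(t/\delta-i)$ and $\eta_i=\langle Z,\varphi_i\rangle$. The $\eta_i$ are independent standard Gaussians. We call $(\tau_i,\tau_{i+1}]$ a *cell*.

Let $\Sigma$ be the measure with atoms $\sqrt\delta\,\eta_i$ at the points $\tau_i$. Define
$$U(t)=\langle Z,k_t\rangle,\qquad k_t(r)=\sqrt\delta\sum_i(t-\tau_i)_+\varphi_i(r)-(t-r)_+ .$$
By (3.1), $k_t(r)=0$ for $|r-t|>3\delta$. Also
$$dU'=\Sigma-dB,\qquad U\prec h^{3/2},\qquad U'\prec h^{1/2},$$
where the bounds follow by scaling and are uniform on $|t|\le N$. Set
$$q_i=\int_{(\tau_i,\tau_{i+1}]}U\,(\Sigma+dB),\qquad Q_i=-\frac1{\sigma\sqrt\delta}\Big(\sigma^2q_i+\mathbf 1_{i\text{ odd}}\frac{h^2}{3\beta}(\eta_i^2-1)\Big).\tag{3.2}$$
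The variable $q_i$ is centered, because
$$\mathbb Eq_i=\sqrt\delta\langle k_{\tau_{i+1}},\varphi_{i+1}\rangle+\int_{\tau_i}^{\tau_{i+1}}k_t(t)\,dt=-\delta^2\!\int(-x)_+\varphi+\delta^2\!\int x_+\varphi=0 .$$
Hence $Q_i=\mathcal Q(A_i)$, where $\|A_i\|_{HS}\le Ch^{3/2}$ and the kernel of $A_i$ is supported in $[\tau_i-2h,\tau_i+2h]^2$.

### 3.2 Absorbing the quadratic term

**Lemma 4.** Let $Z$ be a standard Gaussian vector in a finite-dimensional Euclidean space. Let $w$ be a finite sum of vector fields
$$w_{g,A}(z)=(\langle z,Az\rangle-\operatorname{tr}A)\,g-\langle z,g\rangle Az,\qquad A\text{ symmetric},\quad Ag=0 .$$
There is a standard Gaussian vector $Z'$, a function of $Z$, such that for all $f$ and $p\ge2$,
$$\|\langle Z'-Z-w(Z),f\rangle\|_p\le Cp^{3/2}\,\|\langle w(Z),f\rangle\|_2\,\|w(Z)\|_2 .$$

*Proof.* We have $\operatorname{div}w_{g,A}=-\langle z,g\rangle\operatorname{tr}A=\langle z,w_{g,A}\rangle$. So $|\langle z,w\rangle|$ grows at most linearly, and the flow $\Theta_\tau$ of $w$ exists for all time. Also $\operatorname{div}(we^{-|z|^2/2})=0$, so the flow preserves Gaussian measure.

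Put $Z'=\Theta_1Z$ and $w_f=\langle w,f\rangle$. By Taylor's formula, the quantity to be bounded is
$$\int_0^1(1-\tau)\langle\nabla w_f,w\rangle(\Theta_\tau Z)\,d\tau .$$
Its $L^p$ norm is at most $\|\nabla w_f\|_{2p}\|w\|_{2p}$. Since $w_f$ lies in the second chaos, $\|\nabla w_f\|_2=\sqrt2\|w_f\|_2$. Hypercontractivity finishes the proof. ∎

**Lemma 5.** There are independent standard Gaussians $\xi_i=\eta_i+w_i+e_i$, with $w_i\in\mathcal H_2$, having the following properties. For $j<J_1$, let $I_j$ be the set of $i$ with $\tau_i$ in block $j$. Then, for all $r$,
$$\sum_{i\in I_j,\,i\le r}(w_i-Q_i)\prec h^{3/2},\qquad \sum_{i\in I_j,\,i\le r}e_i\prec h^3\theta_j^{-3/2}.\tag{3.3}$$
For $i\in I_j$, the variables $w_i,e_i$ depend only on increments of $B$ within $2h$ of block $j$. For all other indices, $w_i=e_i=0$.

*Proof.* Discard the $A_i$ for the twenty indices nearest each end of $I_j$. Replace the others by finite-rank spectral truncations with Hilbert–Schmidt error at most $N^{-2}$. By (F1), this does not affect (3.3).

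Let $V_j$ be spanned by the $\varphi_i$ and the ranges of the $A_i$, for $i\in I_j$. These spaces are mutually orthogonal, and orthogonal to the remaining $\varphi_i$. So we may apply Lemma 4 in each $V_j$ separately.

Let $n=|I_j|\asymp1/\theta_j$. Bisect $I_j$ repeatedly, as evenly as possible, down to singletons. For an interval $I$ of this tree with parent $I^+$, put
$$\bar\varphi_I=|I|^{-1}\sum_{i\in I}\varphi_i,\qquad g_I=\bar\varphi_I-\bar\varphi_{I^+},$$
with $\bar\varphi_{I^+}=0$ at the root. Then $|g_I|\le|I|^{-1/2}$ and $\sum_{I\ni i}g_I=\varphi_i$.

Let $\Pi_I$ project $V_j$ onto the orthogonal complement of $\bar\varphi_I$ and of all $\varphi_i$ with $i\notin I$. Put $A_I=\Pi_I(\sum_{i\in I}A_i)\Pi_I$, so that $A_Ig_I=0$. Since the supports have bounded overlap, $\sum_{i\in I}A_i$ has operator norm at most $Ch^{3/2}$ and Hilbert–Schmidt norm at most $Ch^{3/2}|I|^{1/2}$. It annihilates all but boundedly many $\varphi_i$ with $i\notin I$. It therefore differs from $A_I$ by an operator of bounded rank, and
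$$\Big\|A_I-\sum_{i\in I}A_i\Big\|_{HS}\le Ch^{3/2}.\tag{3.4}$$

Take $w=\sum_Iw_{g_I,A_I}$. There are fewer than $2n$ terms, so $\|w\|_2\le Ch^{3/2}n$. Let $f=\sum_{i\in I_j,i\le r}\varphi_i$, and call $I$ *cut* if it contains both $r$ and $r+1$. There are $O(\log n)$ cut intervals.

If $I$ is not cut, then $A_If=0$. In every case $|g_I||A_If|\le Ch^{3/2}$. Also $|\langle g_I,f\rangle|\le1$, and this inner product vanishes unless $I$ is the root or $I^+$ is cut. Finally,
$$\sum_I\langle g_I,f\rangle\sum_{i\in I}Q_i=\sum_{i\in I_j,\,i\le r}Q_i .$$
Together with (3.4), these facts give
$$\Big\|\langle w,f\rangle-\sum_{i\in I_j,\,i\le r}Q_i\Big\|_2\le Ch^{3/2}\log n .$$
In particular $\|\langle w,f\rangle\|_2\le Ch^{3/2}\sqrt n$. Put $\xi_i=\langle Z',\varphi_i\rangle$ and $w_i=\langle w(Z),\varphi_i\rangle$. Then (3.3) follows from (F1) and Lemma 4. ∎

### 3.3 The matrix entries

For $n=N-k$, let $b_{n+1}=-\gamma\xi_{2k}$. Let $a_n$ be the increasing function of $\zeta=-\xi_{2k+1}$ that has the required law. This defines the coupling.

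**Lemma 6.** We have $a_n^2=n+\gamma\sqrt n\,\zeta+\frac2{3\beta}(\zeta^2-1)+\epsilon_n$, with $|\epsilon_n|\le C(1+|\zeta|)^Cn^{-1/2}$.

*Proof.* The variable $X=\beta a_n^2/2$ has a Gamma law of shape $\beta n/2$. If $n$ is bounded or $|\zeta|>n^{1/10}$, the claim follows from the Chernoff bound $X\le C(n+\zeta^2)$.

Otherwise use the Wilson–Hilferty substitution $X=a(1+u/(3\sqrt a))^3$ with $a=\beta n/2-\frac13$. The density of $u$ is log-concave. It is proportional to $\exp(-u^2/2+O(u^4/a))$ for $|u|\le\sqrt a$. So its tails at $\pm z$, for $0\le z\le2n^{1/10}$, are the Gaussian tails times $1+O((1+z^4)/a)$. Hence $u=\zeta+O((1+\zeta^4)/a)$, and expanding the cube gives the claim. ∎

We now insert the amplitude $s$. Put $\xi_i(s)=\eta_i+sw_i+s^2e_i$ and, for $n=N-k$,
$$x(\lambda,s)=\sqrt N\Big(2+h^2\lambda+h^3\big(\tfrac12-\tfrac{s^2}\beta\big)\Big),\qquad c_n=\frac{x(\lambda,s)+\gamma s\,\xi_{2k}(s)}{\sqrt N},$$
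$$\mathsf a_n=\frac1N\Big(n-\gamma\sqrt n\,s\,\xi_{2k+1}(s)+\tfrac{2s^2}{3\beta}\big(\xi_{2k+1}(s)^2-1\big)+s^3\epsilon_n\Big).$$
Let $\bar P_{-1}=0$, $\bar P_0=1$ and $\bar P_{n+1}=c_n\bar P_n-\mathsf a_n\bar P_{n-1}$. Define $\Psi_n(\lambda;s)$ by (1.1), with $x=x(\lambda,s)$ and with $N^{n/2}\bar P_n$ in place of $P_n$. At $s=1$ this is $\Psi_n(\lambda)$. At $s=0$ it is a Hermite function.

## 4. Comparison on one block

### 4.1 An exact embedding

For $n\ge n_1$ put $\alpha_n=\frac12\log\mathsf a_n$ and $p_n=\bar P_n\exp(-\sum_{n_1<m\le n}\alpha_m)$. Also put $p_{n_1-1}=e^{\alpha_{n_1}}\bar P_{n_1-1}$. Then
$$e^{\alpha_{n+1}}p_{n+1}=c_np_n-e^{\alpha_n}p_{n-1}.$$
Let $\tilde y$ be continuous and linear on cells, with the following values for $n=N-k$:
$$\tilde y(\tau_{2k})=p_n,\qquad \tilde y(\tau_{2k+1})=\frac{p_n+p_{n-1}}{1+e^{-\alpha_n}} .$$
On $(kh,(k+1)h)$ put $\varrho=2/(1+e^{\alpha_n})$ and $\tilde v=\tilde y'/\varrho$. All functions with jumps are taken right-continuous.

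On the two halves of this interval, $h\tilde v$ equals $e^{\alpha_n}p_{n-1}-p_n$ and $p_{n-1}-e^{\alpha_n}p_n$. Computing the jumps gives
$$\tilde y'=\varrho\tilde v,\qquad d\tilde v=\tilde y\,\mu,\qquad \mu\{\tau_{2k}\}=\frac{c_n-2}h,\quad\mu\{\tau_{2k+1}\}=-\frac{2\sinh\alpha_n}h,\tag{4.1}$$
where $\mu$ is purely atomic.

Let $\psi$ be the $1$-periodic function equal to $x(1-x)/2$ on $[0,1]$. Define
$$u(t)=s\sigma U(t)+h^2\lambda\,\psi(t/h)+h^2t\,\psi(t/h-\tfrac12),$$
$$\hat y=(1-u)\tilde y,\qquad \hat v=(1+u)\tilde v-u'\tilde y .$$

### 4.2 The comparison

On block $j$ write $\ell=\ell_j$, $\theta=\theta_j$, $Y=(y,-\ell v)$ and $\hat Y=(\hat y,-\ell\hat v)$. Let $\Phi(t,t')$ be the matrix taking $Y(t')$ to $Y(t)$ for solutions of (2.1). It has determinant $1$. In *block units* we divide time by $\ell$ and multiply $v,\tilde v,u',\omega,\mu$ by $\ell$.

In block units, let $\Omega$ be the primitive of $\omega$ vanishing at $t_j$. The pair $(y,v-\Omega y)$ solves a linear ODE with matrix
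$$\begin{pmatrix}\Omega&1\\-\Omega^2&-\Omega\end{pmatrix}.\tag{4.2}$$
The noise part of $\Omega$ is $W(t)=s\sigma\ell(B(t)-B(t_j))$. W.h.p., simultaneously for all $j$, we have $|W|\le CR_j^{1-K/4}=o(1)$ on $\mathcal D_j$. By Gronwall's inequality, $\Phi$ is then within $o(1)$ of the corresponding matrix for $y''=t_jy$. Since $|t_j|\ell^2\le2$, every solution satisfies, for $t,t'$ in the block,
$$|Y(t)|\asymp|Y(t')|,\qquad\int_{t_j}^{t_{j+1}}|y|^2\ge c\,\ell\,|Y(t)|^2 .\tag{4.3}$$

**Proposition 7.** If $K$ is large enough, the following holds w.h.p. For all $j<J_1$, $(\lambda,s)\in\mathcal D_j$ and $t\in[t_j,t_{j+1}]$, every solution of (4.1) satisfies
$$\big|\hat Y(t)-\Phi(t,t_{j+1})\hat Y(t_{j+1})\big|\le C\theta_j^2\,|\hat Y(t_{j+1})| .$$

*Proof.* The exponents in the $\prec$-bounds used here do not depend on $K$. Let $C_0\geq 1$ bound them, and take $K=12(C_0+1)$. Each random term below carries a factor $|s|\ell^{3/2}\le R^{-K/4}$, which absorbs $R^{C_0}$. In particular,
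$$h^{3/2}s\xi_i(s),\quad\xi_i(s)-\eta_i,\quad u,\quad1-\varrho\quad\text{are }O(\theta^{3/2}),\qquad \ell u'=O(\theta^{1/2}).\tag{4.4}$$
Likewise $s^3\epsilon_n/N=O(\theta^{9/2})$, and for $n=N-k$,
$$\alpha_n=\tfrac12\log\tfrac nN-\frac{\gamma s\,\eta_{2k+1}}{2\sqrt n}+O(\theta^3).\tag{4.5}$$

We use the following *averaging bound*. Let $\zeta_i,X_i$ have bounded chaos degree and $L^2$ norm at most $1$. Suppose $\zeta_i$ is centered and depends only on increments of $B$ within $5h$ of $\tau_i$. Suppose $X_i$ depends only on increments to the left of $\tau_i-5h$. Then $\zeta_iX_i$ and $\zeta_{i'}X_{i'}$ are orthogonal for $|i-i'|>20$. By (F1), all partial sums of $\zeta_iX_i$ over the block are $\prec\theta^{-1/2}$. In each application, $\lambda$ and $s$ enter only through scalar prefactors, so the bound is uniform in them.

*Step 1: a Wronskian identity.* Let $y$ solve (2.1), and put
$$\mathcal B=y\hat v-v\hat y=y\tilde v-v\tilde y-u'y\tilde y+u(v\tilde y+y\tilde v).$$
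Each product has at most one non-Lipschitz factor, so the ordinary product rule applies. It gives
$$d\mathcal B=y\tilde y\,\mathcal M+\big(1-\varrho+u(1+\varrho)\big)v\tilde v\,dt+(1-\varrho)u'y\tilde v\,dt,\tag{4.6}$$
where $\mathcal M=\mu-\omega-du'+u(\mu+\omega)$.

*Step 2: the potential term.* Call a term *negligible* if its primitive over the block is uniformly $O(\theta^2)$ in block units. We show that $\mathcal M$ is negligible.

With $z=1-\mathsf a_n=O(\theta^{3/2})$ we have $-2\sinh\alpha_n=z+z^2/2+O(z^3)$. Also $1-n/N=h^2\tau_{2k+1}-h^3/2=O(\theta^2)$. Using (4.4), we find, in the original units,
$$\mu\{\tau_i\}=s\sigma\sqrt\delta\,\xi_i(s)+(-1)^ih^2\big(\tfrac12-\tfrac{s^2}\beta\big)+\begin{cases}h\lambda,&i\text{ even},\\[2pt] h\tau_i+\frac{h^2s^2}{3\beta}(\eta_i^2-1)+\frac\gamma2h^{5/2}\tau_is\eta_i+O(\theta^3/\ell),&i\text{ odd}.\end{cases}$$
The alternating term and the $O(\theta^3/\ell)$ term are negligible. So is the term containing $\tau_is\eta_i$, by averaging.

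The deterministic part of $du'$ has atoms $h\lambda$ at even points and $h\tau_i$ at odd points. Its density is $-(t+\lambda)+2h\psi'(t/h-\frac12)$, and the last summand is negligible. So, up to negligible terms, $\mu-\omega-du'$ consists of the atoms
$$s\sigma\sqrt\delta\,(\xi_i(s)-\eta_i)+\mathbf 1_{i\text{ odd}}\frac{h^2s^2}{3\beta}(\eta_i^2-1).\tag{4.7}$$

Next consider $u(\mu+\omega)$, with sizes in block units. The function $u$ is $s\sigma U$ plus a deterministic $O(\theta^2)$ function. The term $\mu+\omega$ is the sum of $s\sigma(\Sigma+dB)$, a deterministic measure of mass $O(\theta)$ per cell, and a measure of mass $O(\theta^2)$ per cell.

The two noise parts multiply to give $s^2\sigma^2q_i$ on cell $i$, in the original units. The products of a noise part with a deterministic part are centered, local, and of size $\theta^{5/2}$ per cell, so they are negligible by averaging. All other products are $O(\theta^3)$ per cell. Integration by parts and (4.4) show that an incomplete cell contributes $O(\theta^2)$.

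By (3.2) and (4.7), the primitive of $\mathcal M$ in block units therefore equals
$$\ell s\sigma\sqrt\delta\sum_{i\in I_j,\,i\le r}\big(\xi_i(s)-\eta_i-sQ_i\big)+O(\theta^2).$$
By (3.3), the sum is $O(\theta^{3/2})$. Its prefactor is $O(\theta^{1/2})$. So $\mathcal M$ is negligible.

*Step 3: the remaining terms.* Work in block units, and normalize $|Y(t_{j+1})|=|\hat Y(t_{j+1})|=1$. By Step 2 and (4.4), the primitive $\tilde\Omega$ of $\mu$ is $\Omega+O(\theta^{1/2})$. The pair $(\tilde y,\tilde v-\tilde\Omega\tilde y)$ solves the ODE whose matrix is $\varrho$ times (4.2), with $\tilde\Omega$ in place of $\Omega$.

Thus $y$, $\tilde y$, $v-\Omega y$ and $\tilde v-\tilde\Omega\tilde y$ are bounded and Lipschitz, with constants $O(1)$. Integration by parts shows that the first term of (4.6) contributes $O(\theta^2)$. The third term is $O(\theta^2)$ by (4.4).

For the second term, we have $v\tilde v=f_0+f_1W+f_2W^2+O(\theta^{1/2})$, where the $f_a$ are bounded and Lipschitz. By (4.5), its coefficient is $\chi+O(\theta^2)$, where
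$$\chi=s\big(2\sigma U-\tfrac\gamma4h^{3/2}\eta_{2k+1}\big)=O(\theta^{3/2})\qquad\text{on }(kh,(k+1)h).$$
It suffices to show that $\chi W^a\,dt$ is negligible for $a=0,1,2$. On cell $i$, replace $W$ by its value at $\max(t_j,\tau_i-5h)$. This changes the integrand by $O(\theta^2)$. The averaging bound then gives $O(\theta^{5/2}\theta^{-1/2})=O(\theta^2)$.

So $\det(Y,\hat Y)$ varies by $O(\theta^2)$ over the block, for every normalized solution $Y$. Since $\det\Phi=1$, the proposition follows. ∎

## 5. The region $t\ge T_0$

From now on $y=y_\lambda(\cdot\,;s)$ is the solution in (F2), and $\tilde y$ is the function built in Section 4.1. Put
$$m_j=-\ell_jv(t_j)/y(t_j),\qquad \hat m_j=-\ell_j\hat v(t_j)/\hat y(t_j).$$

**Proposition 8.** There are $\mathcal G\in\mathcal H_1$, a symmetric operator $A$ and a real constant $\mathsf c$ satisfying
$$\operatorname{Var}\mathcal G=\tfrac2{3\beta}\log N+O(1),\qquad \mathsf c+\tfrac12\operatorname{Var}\mathcal G\prec h,\qquad\|A\|_{op}\prec h^2,\qquad\|A\|_{HS}\prec h^{3/2},$$
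such that w.h.p., for $s=1$ and $|\lambda|\le3R$,
$$\Psi_{n_0}(\lambda)=S^T_\lambda(T_0)\exp\big(\mathcal G+\mathcal Q(A)+\mathsf c+O_\prec(h^2)\big),\tag{5.1}$$
$$|m_{J_0}-1|\le\tfrac12,\qquad|\hat m_{J_0}-m_{J_0}|\le C\theta_{J_0}^2 .\tag{5.2}$$
For real $\lambda$ in this range, also $\bar P_n>0$ for $0\le n\le n_0$, and $y>0$ on $[T_0,T)$.

### 5.1 An expansion lemma

Consider random functions $d(\lambda,s)=\sum_ks^kd^{(k)}(\lambda)$ that are holomorphic near $s=0$ and real for real arguments. Call $d$ *graded* if $d^{(0)}$ is deterministic, $d^{(1)}(\lambda)\in\mathcal H_1$ and $d^{(2)}(\lambda)\in\mathcal H_0\oplus\mathcal H_2$. The functions $c_n,\mathsf a_n,u,u'$ are graded, and so are the entries of $\Phi$, by Picard iteration. Holomorphic operations preserve this property, so all the terms below are graded.

Call a graded $F$ *admissible* if, uniformly for $|\lambda|\le3R$,
$$F(\lambda,1)=F^{(0)}(\lambda)+F^{(1)}(0)+F^{(2)}(0)+\mathsf m+O_\prec(h^2),$$
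where $\mathsf m\prec h^{3/2}$ is a real constant, and $F^{(2)}(0)-\mathbb EF^{(2)}(0)=\mathcal Q(A)$ with $\|A\|_{op}\prec h^2$ and $\|A\|_{HS}\prec h^{3/2}$. Sums and differences of boundedly many admissible functions are admissible.

**Lemma 9.** Let $d_j$, indexed by a subset of $\{1,\dots,N\}$, be graded. Suppose each depends only on increments of $B$ in an interval that meets at most $R^C$ of the other intervals. Suppose that w.h.p. $d_j$ is holomorphic and bounded by $\mathsf b_j$ on $\{|\lambda|\le\mathsf l_j,\ |s|\le\mathsf r_j\}\supset\mathcal D$. Suppose that, up to factors $R^C$, the triples $(\mathsf b_j,\mathsf l_j,\mathsf r_j)$ are either
$$\text{(i) }\big(h^2j^{2/3},\ j^{2/3},\ j^{1/2}\big)\qquad\text{or}\qquad\text{(ii) }\big(1,\ N^{2/3},\ N^{1/3}j^{1/6}\big).$$
Then $\sum_jd_j$ is admissible.

*Proof.* In both cases, direct summation gives
$$\sum\frac{\mathsf b_j^2}{\mathsf l_j^2\mathsf r_j^2}\prec h^4,\quad\sum\frac{\mathsf b_j}{\mathsf l_j\mathsf r_j^2}\prec h^2,\quad\max\frac{\mathsf b_j}{\mathsf r_j^2}\prec h^2,$$
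$$\sum\frac{\mathsf b_j^2}{\mathsf r_j^4}\prec h^3,\quad\sum\frac{\mathsf b_j}{\mathsf r_j^3}\prec h^{3/2},\quad\sum\frac{\mathsf b_j^2}{\mathsf r_j^6}\prec h^4.$$
For $|\lambda|\le4R$, Cauchy's estimates give
$$|d_j^{(k)}(0)|\le\mathsf b_j\mathsf r_j^{-k},\qquad|d_j^{(k)}(\lambda)-d_j^{(k)}(0)|\le CR\,\mathsf b_j\mathsf l_j^{-1}\mathsf r_j^{-k}.$$
For $k=1,2$ these bounds also hold in $L^2$, up to a constant, by (F1).

By the first sum and the limited dependence, the centered Gaussian $\sum_j(d^{(1)}_j(\lambda)-d_j^{(1)}(0))$ has $L^2$ norm $\prec h^2$. Cauchy's formula on $|\lambda|=4R$ shows that its supremum over $|\lambda|\le3R$ is $\prec h^2$. By the second sum, we may set $\lambda=0$ in all terms with $k\ge2$, at total cost $\prec h^2$.

The second-chaos kernels of the $d_j^{(2)}(0)$ overlap at most $R^C$ times. So the third and fourth bounds give the required estimates for $A$.

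Finally, w.h.p. the remainder $\sum_{k\ge3}d_j^{(k)}(0)$ has modulus at most $2\mathsf b_j\mathsf r_j^{-3}$. Set it to $0$ when this fails, and let $\mathsf m$ be the sum of the means of these truncated variables. The fifth sum gives $\mathsf m\prec h^{3/2}$. Split the variables into $R^C$ families, each consisting of independent variables. Hoeffding's inequality and the sixth sum show that their total is $\mathsf m+O_\prec(h^2)$. ∎

In particular, a single graded function that is w.h.p. $O(N^{-5})$ on $\mathcal D$ is admissible. All localization errors below are of this kind.

### 5.2 Admissibility of the logarithmic ratio

We show that
$$F(\lambda,s)=\log\big(\Psi_{n_0}(\lambda;s)/y_\lambda(T_0;s)\big)$$
is admissible. The weight in (1.1) contributes a constant and $-x(\lambda,s)^2/4$, which is admissible by inspection. It remains to treat $\log y(T_1)$, $\log\bar P_{n_1}$, and
$$F_{\rm mid}=\log\frac{\bar P_{n_0}}{\bar P_{n_1}}-\log\frac{y(T_0)}{y(T_1)} .$$

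For $j\ge J_0$, let $M_j$ take $(y,-\ell_{j+1}v)(t_{j+1})$ to $(y,-\ell_jv)(t_j)$ for solutions of (2.1). For $j<J_1$ define $\hat M_j$ in the same way from $(\hat y,\hat v)$. By Section 4.2, on $\mathcal D_j$,
$$M_j=\begin{pmatrix}\cosh1&\sinh1\\ \sinh1&\cosh1\end{pmatrix}+o(1),\qquad\hat M_j=M_j+O(\theta_j^2).\tag{5.3}$$
So the Möbius maps $m_{j+1}\mapsto m_j$ and $\hat m_{j+1}\mapsto\hat m_j$ send the closed right half-plane, including $\infty$, into the disc $|m-1|\le\frac12$. On that disc they are $\frac12$-Lipschitz. Also
$$y(t_j)/y(t_{j+1})=(M_j)_{11}+(M_j)_{12}\,m_{j+1},\tag{5.4}$$
and the same formula holds with hats.

**The term $\log y(T_1)$.** Up to a deterministic function of $\lambda$, this is the sum over $j\ge J_1$ of the logarithms of (5.4). In the last block, use $\log(M_j)_{12}$ instead. Each term is bounded on $\mathcal D_j$.

Localize term $j$ by restarting the Möbius recursion from $m=1$ at distance $\lceil20R_j\rceil$ blocks to the right, unless $T$ is nearer. The total change is $O(N^{-5})$. Lemma 9(i) applies to $J_1\le j\le N$.

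For each dyadic range $M<j\le2M$ with $M\ge N$, apply it with $(2M,R+\log 2M)$ in place of $(N,R)$. The resulting bounds are negative powers of $M$ times $(R+\log M)^C$. These bounds and the exceptional probabilities are summable over dyadic $M$. Hence $\log y(T_1)$ is admissible, uniformly in $T$.

**The term $\log\bar P_{n_1}$.** Put $z_n=\mathsf a_n\bar P_{n-1}/\bar P_n$. Then
$$z_0=0,\qquad z_{n+1}=\frac{\mathsf a_{n+1}}{c_n-z_n},\qquad\log\bar P_{n_1}=\sum_{n<n_1}\log(c_n-z_n).$$
Let $\vartheta=(1-n_1/N)^{1/2}=(1+o(1))\theta_{J_1}$. Let $\mathcal D'_n$ be $\mathcal D_{J_1}$ with its $s$-radius multiplied by $\min\{1,(2(n+1)/N)^{1/6}\}$. By Lemma 6 and the choice of $K$, on $\mathcal D_n'$ we have
$$|c_n-2|\le\vartheta^2/4,\qquad|\mathsf a_{n+1}|\le1-\vartheta^2/2\qquad(n<n_1).$$
Indeed, the noise terms are $O(R^{C_0-K/4}\vartheta^{3/2})=o(\vartheta^2)$. It follows that the recursion preserves the disc $|z|\le1-\vartheta/2$ and contracts it by a factor at most $1-\vartheta/2$.

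Localize each term by restarting from $z=0$ exactly $\lceil R/\vartheta^2\rceil$ steps earlier, when there are that many steps. The total change is $O(N^{-5})$, and Lemma 9(ii) applies.

Moreover, $-\tilde v(T_1)/\tilde y(T_1)=(1-z_{n_1})/h$. With (4.4), this gives $\operatorname{Re}\hat m_{J_1}\ge0$ and $|\hat m_{J_1}|\le C/\vartheta$, both for the true value and for the localized one.

**The term $F_{\rm mid}$.** By definition,
$$\frac{\bar P_{n_0}}{\bar P_{n_1}}=\frac{\hat y(T_0)}{\hat y(T_1)}\cdot\frac{1-u(T_1)}{1-u(T_0)}\exp\sum_{n_1<n\le n_0}\alpha_n .$$
By (4.5), we can therefore write
$$F_{\rm mid}=\text{const}+s\Lambda+\sum_{J_0\le j<J_1}d_j,\qquad\Lambda=\sigma\big(U(T_0)-U(T_1)\big)-\sum_{n_1<n\le n_0}\frac{\gamma\,\eta_{2(N-n)+1}}{2\sqrt n}.\tag{5.5}$$
Here $d_j$ is the difference of the logarithms of (5.4) with and without hats, plus the remainders from (4.5) in block $j$. At the two ends we also include the remainder $\log(1-u)+s\sigma U$, with the appropriate sign. All these remainders total $O(\theta_j^2)$ per block.

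Localize both Möbius recursions as before. When the restart point lies before $T_1$, contraction and (5.3) show that the two localized slopes differ by $O(\theta_j^2)$. Hence
$$|d_j|\le C\theta_j^2\quad\text{on }\mathcal D_j .\tag{5.6}$$
For the last $O(R)$ blocks, start the hatted recursion from the localized $\hat m_{J_1}$. There $d_j\prec1\prec\theta_j^2$. Lemma 9(i) now applies. This proves that $F$ is admissible.

The same contraction proves (5.2). For real $\lambda$ and $s=1$, the factors $c_n-z_n$ are positive. Within each block $j\ge J_0$ we have $\Phi(t,t_{j+1})_{11}\ge\frac12$, and $\Phi(t,t_{j+1})_{12}>0$ for $t<t_{j+1}$. With Proposition 7 and the bounds on the slopes, this gives the positivity statements.

By (F2) and (F3), $F^{(0)}(\lambda)\prec h^2$ once $T$ is large. So (5.1) holds with
$$\mathcal G=G_T+F^{(1)}(0),\qquad\mathsf c=\mathbb EF^{(2)}(0)+\mathsf m-\tfrac12\operatorname{Var}G_T .$$

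### 5.3 The variance and the mean

Set $\lambda=0$. Let $L(t)$ and $\tilde L(n)$ be the coefficients of $s$ in $\log y(t)$ and $\log\bar P_n$. Put $H(t)=G_T-L(t)$.

By variation of constants, the kernel of $L(t)$ is $\sigma$ times the diagonal of the Dirichlet Green function of $-\partial_r^2+r$ on $[t,T]$. For $1\le t\le T/2$, the standard asymptotics of $\mathrm{Ai}$ and $\mathrm{Bi}$ show that this diagonal is
$$\frac{1-e^{-\frac43(T^{3/2}-r^{3/2})}}{2\sqrt r}+O\big(r^{-2}+r^{-1/2}e^{-\sqrt t\,(r-t)}\big).$$
Integration by parts shows that the kernel of $G_T/\sigma$ has the same main term, with error $O(r^{-2})$ for $r\ge1$. Therefore $H(t)$ has kernel
$$\frac\sigma{2\sqrt{1+r}}+O\big((1+r)^{-3/2}\big)\ \text{ on }[0,t],\qquad O\big(r^{-2}+r^{-1/2}e^{-\sqrt t(r-t)}\big)\ \text{ on }[t,T].\tag{5.7}$$

**Variance.** We have $\mathcal G=H(T_1)+\tilde L(n_1)+F^{(1)}_{\rm mid}$. By (5.7), $\operatorname{Var}H(T_1)=\beta^{-1}\log T_1+O(1)$.

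Let $\mathsf J$ be the $n_1\times n_1$ Jacobi matrix with zero diagonal and off-diagonal entries $\sqrt n$. Put $x=x(0,0)$ and $\mathsf G=(x-\mathsf J)^{-1}$. Differentiating the log-determinant gives
$$\operatorname{Var}\tilde L(n_1)=\frac2\beta\sum_n\big(\mathsf G_{nn}^2+\mathsf G_{n,n+1}^2\big).$$
Since $\|\mathsf J\|/x\le1-\vartheta^2/2$, all entries of $\mathsf G$ are $\prec N^{-1/2}$, and the Neumann series can be truncated after $R^C$ terms.

For $\sqrt N\le n\le n_1-\sqrt N$ we may therefore freeze the off-diagonal entries at $\sqrt n$, with relative error $\prec N^{-1/2}$. The frozen values are $\mathsf G_{nn}=(x^2-4n)^{-1/2}$ and $\mathsf G_{n,n+1}=\mathsf G_{nn}(1+O(\sqrt{1-n/N}))$. The other indices contribute $o(1)$. Summing,
$$\operatorname{Var}\tilde L(n_1)=\frac1\beta\log\frac N{N-n_1}+O(1)=\frac1\beta\log\frac1{h^2T_1}+O(1).$$
The kernel of $\tilde L(n_1)$ is supported in $[T_1-2h,\infty)$. So its covariance with $H(T_1)$ is $o(1)$, by (5.7).

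Next, $\|\Lambda\|_2\le C\vartheta$. By (5.6) and Cauchy's estimate, $\|d_j^{(1)}\|_2\le CR^{K/4}\theta_j^2j^{-1/2}$, except in the last $O(R)$ blocks, where it is $\prec N^{-1/2}$. The range of dependence is $O(R)$ blocks. Thus $\operatorname{Var}\sum_jd_j^{(1)}\le CR^{1+K/2}\vartheta^4+R^C/N$, and $\|F^{(1)}_{\rm mid}\|_2\le C/R$. Since $R\ge\log N$, we conclude that $\operatorname{Var}\mathcal G=\frac2{3\beta}\log N+O(1)$.

**Mean.** The coefficient of $s^2$ in $y(T_0)$ is an iterated backward Itô integral, so it is centered.

The polynomial $\bar P_{n_0}$ is affine in each $c_n$ and each $\mathsf a_n$. Their coefficients of $s$ are independent and centered. Their coefficients of $s^2$ are centered, apart from the shift in $x(\lambda,s)$. So the coefficient of $s^2$ in $\Psi_{n_0}(0;s)/\Psi_{n_0}(0;0)$ has mean $-\frac h\beta\partial_\lambda\log\Psi_{n_0}(0;0)$. By (F3) and Cauchy's estimate this is $\prec h$. Taking logarithms,
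$$\mathbb EF^{(2)}=\tfrac12\operatorname{Var}L(T_0)-\tfrac12\operatorname{Var}\tilde L(n_0)+O_\prec(h).$$
Since $F^{(1)}=\tilde L(n_0)-L(T_0)$, this rearranges to
$$\mathsf c+\tfrac12\operatorname{Var}\mathcal G=\operatorname{Cov}\big(H(T_0),F^{(1)}\big)+O_\prec(h).$$

By (5.7), the kernel of $H(T_0)$ is $\prec(1+r)^{-2}$. We pair it with each part of $F^{(1)}=F^{(1)}_{\rm mid}+\tilde L(n_1)-L(T_1)$:

- The sum in $\Lambda$ has a kernel bounded by $Ch$, and the $U$ terms have $L^2$ norm $O(h^{3/2})$. These contribute $\prec h$.
- The variable $d_j^{(1)}$ has norm $\prec h^2j^{1/6}$ and is supported within $R^C\ell_j$ of $t_j$. It contributes $\prec h^2j^{1/6}j^{-3/2}$, which sums to $\prec h^2$.
- The last two terms are supported in $[T_1-2h,\infty)$. We have $\|\tilde L(n_1)\|_2\prec1$, and the kernel of $L(T_1)$ is $O(r^{-1/2})$. They contribute $\prec T_1^{-3/2}\prec h^3$.

This completes the proof of Proposition 8. ∎

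## 6. Proofs of Theorems 1 and 2

Now $s=1$, $\ell=\ell_{J_0}$ and $\theta=\theta_{J_0}$. We have $\ell^{-1}\prec1$ and $\theta\prec h$, and there are at most $R^C$ blocks to the left of $T_0$.

### 6.1 Proof of Theorem 1

*Step 1: crossing the turning point.* Let $|\lambda|\le3R$ and $\nu=\operatorname{Im}\lambda\ge\epsilon_*:=R^{C_1}h^2$, where $C_1$ is large. The lower half-plane follows by conjugation. Put $\mathcal J(Y)=\operatorname{Im}(\overline{Y_1}Y_2)/|Y|^2$. This is a smooth function on the projective line, so
$$|\mathcal J(Y)-\mathcal J(Y')|\le C\frac{|\det(Y,Y')|}{|Y||Y'|}.\tag{6.1}$$

For solutions of (2.1), $\frac d{dt}\operatorname{Im}(\overline{Y_1}Y_2)=-\ell\nu|y|^2$. By (4.3), if $\mathcal J\ge0$ at the right end of a block, then $\mathcal J\ge c\nu\ell^2$ at its left end. Since $y(T)=0$, we get $\mathcal J(Y(T_0))\ge c\nu\ell^2$. Because $\nu\ell^2\gg\theta^2$, induction using (5.2) and Proposition 7 gives
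$$\mathcal J(\hat Y(t_j))\ge\tfrac c2\nu\ell^2\qquad(j\le J_0).$$

Fix $t=kh\in[-R,R]$. Let $X$ be the solution vector of (2.1) with $X(t)=(0,1)$. Then $\mathcal J(X)\le0$ to the right of $t$. So (6.1) gives
$$|\det(\hat Y,X)|\ge c\nu\ell^2|\hat Y||X|\qquad\text{at every }t_j\in[t,T_0].$$
By Proposition 7, this determinant changes by a factor $1+O(\theta^2/(\nu\ell^2))$ across each block, or part of a block, as we move left from $T_0$. At $t$ it equals $\hat y(t)$. The determinant $\det(Y,X)$ is constant and equals $y(t)$. Comparing the two determinants at $T_0$ by (5.2), we obtain
$$\frac{\hat y(t)}{\hat y(T_0)}=\frac{y(t)}{y(T_0)}\big(1+O_\prec(h^2/\nu)\big).\tag{6.2}$$

By the definitions and (4.5),
$$\frac{\Psi_{N-k}}{\Psi_{n_0}}=\frac{\hat y(t)}{\hat y(T_0)}\cdot\frac{1-u(T_0)}{1-u(t)}\prod_{n_0<n\le N-k}\frac{a_n}{\sqrt n}=\frac{\hat y(t)}{\hat y(T_0)}\,e^{\Xi_k+O_\prec(h^2)},\tag{6.3}$$
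where
$$\Xi_k=\sigma\big(U(t)-U(T_0)\big)-\sum_{n_0<n\le N-k}\frac{\gamma\,\eta_{2(N-n)+1}}{2\sqrt n}\in\mathcal H_1,\qquad\|\Xi_k\|_2\prec h .$$

*Step 2: an exactly Gaussian factor.* Write $\mathcal G+\Xi_k=\langle Z,f\rangle$, and let $\Pi$ project onto $f^\perp$. With $A$ from Proposition 8,
$$\|A-\Pi A\Pi\|_{HS}\le2\|A\|_{op}\prec h^2 .$$
Let $A'$ be a finite-rank spectral truncation of $\Pi A\Pi$ with Hilbert–Schmidt error at most $h^2$. Apply Lemma 4 to $w=w_{g,A'}$ with $g=f/|f|^2$. Here $\langle w,f\rangle=\mathcal Q(A')$ and $\|w\|_2\prec h^{3/2}$. Hence
$$\mathfrak G_k:=\langle Z',f\rangle+\mathsf c=\mathcal G+\Xi_k+\mathcal Q(A)+\mathsf c+O_\prec(h^2).$$
This variable is exactly Gaussian, with mean $\mathsf c$ and variance $\operatorname{Var}\mathcal G+O_\prec(h)$. Proposition 8 now gives (1.2) and (c).

By (F2), we can choose $T$ so large that w.h.p. $|S^T_\lambda(kh)/\mathrm{SAi}_\lambda(kh)-1|\le h^2$ for all the $k$ and $\lambda$ in Step 1. Combining (5.1), (6.2) and (6.3), with $C_1$ large enough, gives
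$$\left|\frac{e^{-\mathfrak G_k}\Psi_{N-k}(\lambda)}{\mathrm{SAi}_\lambda(kh)}-1\right|\le\frac{\epsilon_*}{|\operatorname{Im}\lambda|}\qquad(|\lambda|\le3R,\ |\operatorname{Im}\lambda|\ge\epsilon_*).\tag{6.4}$$
This proves (b), and it proves (a) when $|\operatorname{Im}\lambda|\ge\frac14$.

*Step 3: the real axis.* Fix $E\in[-R,R]$, and put
$$D(\lambda)=e^{-\mathfrak G_k}\Psi_{N-k}(\lambda)-\mathrm{SAi}_\lambda(kh),\qquad M=\max_{|\lambda-E|\le3/4}|\mathrm{SAi}_\lambda(kh)| .$$
Since $P_{N-k}$ has real zeros, $|\Psi_{N-k}|$ increases with $|\operatorname{Im}\lambda|$ on vertical lines. So (6.4) at height $\epsilon_*$ gives $|D|\le3M$ when $|\lambda-E|\le\frac12$ and $|\operatorname{Im}\lambda|\le\epsilon_*$. Hence $|D(\lambda)|\,|\operatorname{Im}\lambda|\le3M\epsilon_*$ throughout the disc $|\lambda-E|\le\frac12$.

On the boundary circle, $|(\lambda-E)^2-\frac14|=|\operatorname{Im}\lambda|$. The maximum principle for $((\lambda-E)^2-\frac14)D(\lambda)$ yields $|D(E+i\nu)|\le12M\epsilon_*$ for $|\nu|\le\frac14$. This proves (a). ∎

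### 6.2 Proof of Theorem 2

Let $\lambda$ be real. Write $Y=|Y|(\sin\phi,\cos\phi)$ and $\hat Y=|\hat Y|(\sin\hat\phi,\cos\hat\phi)$, with both angles in $(0,\pi/2)$ at $T_0$. Follow the angles continuously as $t$ decreases, taking the small increment at each jump of $\hat Y$. They cross $\pi\mathbb Z$ only upwards, and only at zeros of $y$ and $\tilde y$ respectively.

The zeros of $\tilde y$ correspond to the sign changes of $(P_n)$. Use Sturm's oscillation theorems and the positivity in Proposition 8. For $|\lambda|\le3R$ they give
$$\lfloor\hat\phi(0;\lambda)/\pi\rfloor=\#\{i:\lambda_i\ge\lambda\},\qquad\lfloor\phi(0;\lambda)/\pi\rfloor=\#\{i:\mathfrak z_i^T\ge\lambda\}.$$
Here $-\mathfrak z^T_i$ are the Dirichlet eigenvalues of $-\partial_t^2+t+\sigma B'$ on $[0,T]$. For the oscillation theory with white noise, and for the convergence $\mathfrak z_i^T\to\mathfrak z_i$, see [RRV, §3].

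Let $\mathcal F_j^\lambda$ be the increasing map that sends the angle of a solution of (2.1) at $t_{j+1}$ to its angle at $t_j$. The identity $(y\,\partial_\lambda v-v\,\partial_\lambda y)'=y^2$ and (4.3) give
$$\partial_\lambda\mathcal F^\lambda_j=-\frac{\ell\int_{t_j}^{t_{j+1}}y^2}{|Y(t_j)|^2}\le-c\ell^2 .$$
In the same way, $\partial_\lambda\phi(T_0;\lambda)\le-c\ell^2$.

Proposition 7 holds at all intermediate times, so it applies to the lifted angles:
$$\hat\phi(t_j)=\mathcal F_j^\lambda(\hat\phi(t_{j+1}))+O(\theta^2).$$
Also $\hat\phi(T_0)=\phi(T_0)+O(\theta^2)$, by (5.2). Take $\Delta=C\theta^2/\ell^2\prec h^2$ with $C$ large. Downward induction on $j$ gives
$$\phi(t_j;\lambda+\Delta)\le\hat\phi(t_j;\lambda)\le\phi(t_j;\lambda-\Delta)\qquad(|\lambda|\le2R).$$
At $t_j=0$ this implies $|\lambda_i-\mathfrak z_i^T|\le\Delta$ whenever $|\mathfrak z^T_i|\le\frac32R$. Taking $T$ large proves the first assertion.

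The law of each $\mathfrak z_i$ is log-concave, as observed in [BKM]. Indeed, the density of the ordered ensemble is log-concave, and log-concavity passes to marginals and weak limits. This law is not a point mass: adding $e^{-t}$ to the potential strictly moves each eigenvalue, yet gives an equivalent law for the potential, by Cameron–Martin.

So $\mathfrak z_i$ has a bounded density and exponential tails. Taking $R=(\log N)^2$ gives the second assertion. ∎

## 7. Proof of Theorem 3

Let $\mathsf g(x)=\sum_i(x-x_i)^{-1}$, where the $x_i$ are the zeros of $P_N$ and $x\notin\mathbb R$. Integrating by parts in the ensemble density gives the classical first loop equation
$$\mathbb E\big[\mathsf g^2+2\kappa\,\mathsf g'-x\,\mathsf g+N\big]=0 .$$
Put $S_N=\Psi_N'/\Psi_N=h^{1/2}(\mathsf g(x)-x/2)$. The equation becomes
$$\mathbb E\big[S_N^2+2\kappa S_N'\big]=h\big(\tfrac{x^2}4-N-\kappa\big)=\lambda+\tfrac{h^2}4(\lambda+\kappa h)^2.\tag{7.1}$$

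Let $S=\partial_\lambda\log\mathrm{SAi}_\lambda(0)$, and fix a compact set in the upper half-plane. On it, $|S_N|\le CN$ deterministically. Apply Theorem 1(b) with $R=N^{c'}$ for a small $c'$. By Cauchy's estimate, $\sup|S_N-S|\le h$ with probability at least $1-e^{-N^{c'}}$.

Thus $\mathbb P(\sup|S|>CN+1)\le e^{-N^{c'}}$ for every large $N$, so $\sup|S|$ has all moments. It follows that $\sup|S_N-S|\to0$ in every $L^p$ under these couplings. In particular, all moments of $\sup|S_N|$ are bounded in $N$. Passing to the limit in (7.1),
$$\mathbb E\big[S^2+2\kappa S'\big]=\lambda.\tag{7.2}$$

Now take an arbitrary coupling, and put $\tilde S(\lambda)=aS_N(a\lambda+b)$. On $|\lambda-2i|\le\frac12$ we have
$$\big|\tilde S^2+2\kappa\tilde S'-S^2-2\kappa S'\big|\le C\,\mathcal E\sup_{|\lambda'-2i|\le1}\big(1+|S(\lambda')|^2+|\tilde S(\lambda')|^2\big).$$
When $\mathcal E\le\frac12$, this follows from Cauchy's estimate for the logarithm of the ratio defining $\mathcal E$. When $\mathcal E>\frac12$, it follows from Cauchy's estimate for $S'$ and $\tilde S'$.

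Take expectations, and use (7.1), (7.2) and the Cauchy–Schwarz inequality. We obtain
$$\sup_{|\lambda-2i|\le1/2}\Big|(a^3-1)\lambda+a^2b+\tfrac14a^2h^2(a\lambda+b+\kappa h)^2\Big|\le C\|\mathcal E\|_2 .$$
So all three coefficients of this quadratic polynomial are $O(\|\mathcal E\|_2)$. The leading coefficient gives $h^2\le C\|\mathcal E\|_2$. The other two then give $|a-1|+|b|\le C\|\mathcal E\|_2$. ∎
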